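# Infinite thermal conductivity of two-dimensional anharmonic crystals with conservative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unpinned anharmonic crystal in two dimensions, perturbed by a noise which acts only on the momenta and conserves both energy and momentum. For harmonic interactions its Green–Kubo conductivity is known to be infinite, whereas for anharmonic ones only upper bounds were available. We prove that the conductivity is infinite for every even, uniformly convex potential with bounded higher derivatives, at every temperature and for every positive strength of the noise. More precisely, the Laplace transform at $\lambda$ of the energy current autocorrelation lies between multiples of $\log\log(1/\lambda)$ and $\log(1/\lambda)$. The anharmonicity need not be small.

## 1 Introduction

The standard microscopic model of an insulating solid is a lattice of coupled oscillators. On the torus $\mathbb T=(\mathbb Z/N\mathbb Z)^2$, with unit vectors $\mathsf e_1,\mathsf e_2$, its Hamiltonian is

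$$H=\frac12\sum_{x\in\mathbb T}|p_x|^2+\sum_{x\in\mathbb T}\sum_{i=1,2}V(q_{x+\mathsf e_i}-q_x),\tag{1.1}$$

where $q_x,p_x\in\mathbb R^m$ are the displacement and the momentum of the atom $x$. The Green–Kubo formula expresses the thermal conductivity as the time integral of the autocorrelation of the energy current. Since (1.1) conserves momentum, long sound waves decay slowly, and this integral is expected to diverge in dimensions one and two [BLR, LLP1, LLP2]. In dimension two the predicted divergence is logarithmic, in agreement with simulations [LL, WHL].

Basile, Bernardin and Olla [BBO1, BBO2] proposed to attack the problem by adding a noise with the same conservation laws. For harmonic $V$ they computed the autocorrelation and found an infinite conductivity in dimensions one and two. For uniformly convex anharmonic $V$ they obtained diverging upper bounds, and left open whether the conductivity is infinite. Bernardin and Gonçalves [BG] proved divergence for a related one-dimensional system with exponential interactions. Lower bounds from quadratic conserved quantities appear in [P, D], but there divergence requires unproved clustering assumptions. Logarithmic superdiffusion in two dimensions is known for lattice gases, diffusions in random drifts and stochastic PDEs [LQSY, LRY, TV, CMT, M], whose invariant measures are product or Gaussian. To our knowledge, divergence has not been proved for (1.1) with a genuinely anharmonic potential.

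Here we answer the question of [BBO2] in dimension two. The generator of the dynamics is

$$L=A+\gamma S,\qquad S=\sum_{\{x,y\}}S_{xy},\qquad\gamma>0,\tag{1.2}$$

where $A$ is the Liouville operator of (1.1) and the sum runs over pairs of neighbours. We allow either of two noises.

* (a) $S_{xy}F=F^{xy}-F$, where $F^{xy}$ is $F$ with $p_x$ and $p_y$ exchanged.
* (b) For $m\ge2$, $S_{xy}$ is the Laplace–Beltrami operator in the direction of $p_y-p_x$, with $p_x+p_y$ and $|p_y-p_x|$ frozen. For $m=2$ this is the noise of [BBO2].

The process starts from the Gibbs measure, proportional to $e^{-\beta H}$, with $q$ taken modulo constants. The total mechanical energy current in direction $i$ is

$$J^i=-\frac12\sum_x(p_x+p_{x+\mathsf e_i})\cdot V'(q_{x+\mathsf e_i}-q_x),\tag{1.3}$$

and the object of interest is

$$\kappa_N(\lambda)=\frac{\beta^2}{N^2}\int_0^\infty e^{-\lambda t}\,\mathbf E\big[J^i(t)J^i(0)\big]\,dt,\tag{1.4}$$

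which does not depend on $i$. Up to a constant contributed by the noise, the Green–Kubo conductivity is obtained by letting $N\to\infty$ and then $\lambda\to0$.

To see what has to be proved, suppose that a sound wave with wave vector $n$ is damped at rate $\mathcal D(n)|n|^2$. One then expects

$$\kappa_N(\lambda)\approx\int_{|n|\le1}\frac{dn}{\lambda+\mathcal D(n)|n|^2}.$$

The integral diverges if $\mathcal D(n)\lesssim\log(1/|n|)$. A bound by $\log(1/\lambda)$, or by any higher power of $\log(1/|n|)$, would give nothing. The damping must therefore be controlled with almost no loss. We do so under the following hypothesis.

**Assumption 1.1.** The potential $V:\mathbb R^m\to\mathbb R$ is smooth and even, its Hessian satisfies $c_-\le V''\le c_+$ for some $0<c_-\le c_+$, and its derivatives of each order higher than two are bounded.

The ratio $c_+/c_-$ is arbitrary. Our main result is the following.

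**Theorem 1.2.** *Let $m\geq1$ and $\beta,\gamma>0$, let $V$ satisfy Assumption 1.1, and let $S$ be as in (a) or (b). There exist $C,\lambda_0>0$ such that, for all $\lambda\le\lambda_0$ and $N\ge1/\lambda$,*

$$C^{-1}\log\log(1/\lambda)\le\kappa_N(\lambda)\le C\log(1/\lambda).\tag{1.5}$$

*In particular, $\lim_{\lambda\to0}\liminf_{N\to\infty}\kappa_N(\lambda)=\infty$.*

The upper bound (Proposition 3.3) follows the method of [BBO2]. For the lower bound (Proposition 3.4) we start from the idea used by Cannizzaro and Kiedrowski [CK] for the two-dimensional stochastic Navier–Stokes equation, which goes back to [LQSY, CES]. One writes the Laplace transform as a variational problem, inserts a quadratic function with an explicit Fourier multiplier, and bounds the effect of the antisymmetric part of the generator.

Two new obstacles appear. First, the noise does not act on positions, so the quadratic function must be corrected, in the spirit of hypocoercivity [DMS]. A second correction is needed because the noise conserves the kinetic energy. Second, the positions are neither independent nor Gaussian, so their Wiener chaos expansion is unavailable. We replace it by a Stein kernel with optimal fluctuation bounds (Proposition 2.4). The kernel comes from a Helffer–Sjöstrand representation [HS, NS], and the bounds adapt an argument of Marahrens and Otto [MO].

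**Remark 1.3.** The theorem establishes the divergence but not its exact order, which we expect to be $\log(1/\lambda)$. It does not cover $\gamma=0$, nor potentials with unbounded Hessian such as the quartic one.

### Notations and function spaces

Replacing $V$ by $\beta V(\cdot/\sqrt\beta)$ and rescaling $q$ and $p$, we may take $\beta=1$. Throughout, $\lambda$ is small, $N\ge1/\lambda$ and $\mathsf L=\log(1/\lambda)$. Constants hidden in $\lesssim$ depend only on $V$, $m$ and $\gamma$. The dot product is bilinear, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|$ is the $L^2$ norm for the Gibbs measure. For a family of random variables, $\|\cdot\|^2$ is the sum of the squared norms. Tensors are estimated entry by entry.

For a bond $b=(x,i)$ let $\nabla_bq=q_{x+\mathsf e_i}-q_x$. Let $\mathsf G$ be the space of gradients $\eta=\nabla q$, and let $\mathsf P$ be the orthogonal projection of bond fields onto $\mathsf G$. Under the Gibbs measure the momenta are independent standard Gaussians, and $\eta$ is independent of them with law $\nu\propto e^{-U}$, where $U(\eta)=\sum_bV(\eta_b)$. We write $a(b)=V''(\eta_b)$.

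A hat denotes the unitary Fourier transform on $\mathbb T^j$. For a wave vector $n$ put $\omega_n^2=\sum_i|e^{\mathrm in_i}-1|^2$. Then $\omega_{n+n'}\le\omega_n+\omega_{n'}$ and, for $1/N\le s\le1/2$,

$$\#\{n:\omega_n\le s\}\lesssim N^2s^2,\qquad\sum_n\frac1{s^2+\omega_n^2}\lesssim N^2\log\frac1s.\tag{1.6}$$

A *mode* is a pair $k=(n,\alpha)$ with $n\ne0$ and $1\le\alpha\le m$. We set $-k=(-n,\alpha)$ and $\omega_k=\omega_n$, and identify a mode with its wave vector when the component plays no role. With $\mathsf u_\alpha$ the canonical basis of $\mathbb R^m$, define

$$f_k(x)=N^{-1}e^{\mathrm in\cdot x}\mathsf u_\alpha,\qquad e_k=\omega_k^{-1}\nabla f_k,\qquad p_k=f_k\cdot p,\qquad\eta_k=e_k\cdot\eta.$$

The $e_k$ form an orthonormal basis of the complexification of $\mathsf G$, with $e_k\cdot e_l=\mathbf 1_{l=-k}$.

### 1.1 Preliminaries on log-concave measures

Let $D$ be the gradient on $\mathsf G$, let $D_k=e_k\cdot D$, and put $\|F\|_D^2=\|F\|^2+\|DF\|^2$. The Hessian of $U$ is $\mathsf Pa\ge c_-$. By the Bakry–Émery criterion [BE], $\nu$ satisfies a logarithmic Sobolev inequality uniformly in $N$, and

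$$\operatorname{Var}F\lesssim\|DF\|^2.\tag{1.7}$$

The operators $\delta_k=D_kU-D_k$ commute with each other and satisfy $\mathbb E[F\,\delta_kG]=\mathbb E[G\,D_kF]$. The divergence of a vector field $Z=\sum_kZ_ke_k$ is $D^*Z=\sum_k\delta_kZ_k$, and

$$D(D^*Z)=\sum_k\delta_kDZ_k+\mathsf PaZ.\tag{1.8}$$

Pairing (1.8) with $\bar Z$ and integrating by parts gives

$$\|D^*Z\|\lesssim\|Z\|_D.\tag{1.9}$$

The gradient in $q_x$ is denoted by $\partial_x$, and its adjoint is $\partial_x^*=\partial_xU-\partial_x$. We have

$$\partial_xF=(\nabla^*DF)(x)=\sum_l\omega_lf_l(x)D_{-l}F,\qquad\sum_x\partial_x^*\cdot G(x)=D^*\nabla G.\tag{1.10}$$

Finally, suppose that a measure satisfies a logarithmic Sobolev inequality with respect to a gradient $\mathbf D$. Then for $r>2$ and $\epsilon>0$ (see [MO]),

$$\|X\|_{L^r}\le C(r,\epsilon)\|X\|_{L^2}+\epsilon\,\|\mathbf DX\|_{L^r}.\tag{1.11}$$

Indeed, let $\|X\|_{L^r}=1$. The entropy of $|X|^r$ is at most $C_r\|\mathbf DX\|_{L^r}^2$, and by Jensen's inequality it is at least $\log(1/\|X\|_{L^2})$. So either $\epsilon\|\mathbf DX\|_{L^r}\ge1$, or $\|X\|_{L^2}\ge e^{-C_r/\epsilon^2}$.

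## 2 The invariant measure

This section concerns only $\nu$. We write each $\eta_k$ as the divergence of a vector field and estimate the fluctuations of that field. Both steps use an auxiliary dynamics, unrelated to (1.2).

### 2.1 The auxiliary Langevin dynamics

Let $\xi$ be a standard Brownian motion in the space of bond fields, and consider

$$d\eta_t=-\mathsf PV'(\eta_t)\,dt+\sqrt2\,\mathsf P\,d\xi_t,\qquad\eta_0\sim\nu.\tag{2.1}$$

This process is stationary, with generator $-D^*D$. Put $a_t=V''(\eta_t)$. We shall meet the forward and backward equations

$$\dot\psi_t=-\mathsf Pa_t\psi_t+\mathsf P\zeta_t,\qquad\psi_0=\mathsf P\zeta_0',\tag{F}$$

$$-\dot\psi_t=-\mathsf Pa_t\psi_t+\mathsf P\zeta_t,\qquad\psi_t\in\mathsf G\text{ bounded as }t\to\infty.\tag{B}$$

For a bond $b$ and $\theta>0$ define the weight $w_{b,\theta}(b')=(1+d(b,b'))^{-\theta}$, where $d$ is the distance between base points on the torus.

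**Lemma 2.1.** *There is $\theta_0>0$ with the following property. Let $0\le\theta\le\theta_0$ and $w=w_{b,\theta}$, and let $a_t$ be any measurable family with $c_-\le a_t(b')\le c_+$. Then the solution of (F) with $\zeta=0$ satisfies $|w\psi_t|\le2e^{-c_-t/2}|w\zeta_0'|$.*

*Proof.* We first show, by Stein's argument for power weights [St], that $w\mathsf Pw^{-1}$ has operator norm at most $1+C\theta$. Place $b$ at the origin and write $\langle x\rangle=1+d(x,0)$. The kernel of $\mathsf P$ consists of second differences of the Green function of the torus, so it is $O(\langle x-y\rangle^{-2})$ uniformly in $N$. Hence, for $\theta\le1/4$, the kernel of $w\mathsf Pw^{-1}-\mathsf P$ is bounded by $C\theta$ times

$$\frac1{\langle x-y\rangle\langle x\rangle}\quad\text{if }\tfrac12\le\tfrac{\langle y\rangle}{\langle x\rangle}\le2,\qquad\qquad\frac1{\langle x-y\rangle^2}\Big(\frac{\langle x\rangle}{\langle y\rangle}+\frac{\langle y\rangle}{\langle x\rangle}\Big)^{1/2}\quad\text{otherwise}.$$

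Summing this expression against $\langle y\rangle^{-1}$ gives $O(\langle x\rangle^{-1})$, and the same holds with $x$ and $y$ exchanged. Schur's test proves the claim.

Let $c_0=(c_++c_-)/2$. On $\mathsf G$ we have $\mathsf Pa_t=c_0+\mathsf P(a_t-c_0)$, and $a_t-c_0$ has norm at most $c_0-c_-$. By Gronwall's lemma, $|w\psi_t|$ decays at rate $c_0-(1+C\theta)(c_0-c_-)$, which exceeds $c_-/2$ for small $\theta$. ∎

Let $\mathbf D_h$ be the derivative with respect to $(\eta_0,\xi)$ in the Cameron–Martin direction $h$. The law of $(\eta_0,\xi)$ satisfies a logarithmic Sobolev inequality uniformly in $N$, by [BE, G] and tensorisation. Differentiating (2.1) gives

$$|\mathbf D_h\eta_t|\lesssim|h|.\tag{2.2}$$

By a *field* we mean a family $\psi_t(b)$ of functions of $(\eta_0,\xi)$ with two properties. For fixed $N$ they are bounded and Lipschitz, uniformly in $t$. Moreover, translating $(\eta_0,\xi)$ by $y$ translates $\psi$ and multiplies it by a deterministic phase $e^{\mathrm in\cdot y}$. Set

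$$\mathfrak m^\theta_{t,b}(\psi)=\sup_{b'}w_{b,\theta}(b')|\psi_t(b')|,\qquad\mathfrak M^\theta_{t,b}(\psi)=\sup_{|h|\le1}|w_{b,\theta}\,\mathbf D_h\psi_t|,\qquad[\psi]_r=\sup_{t,b}\|\psi_t(b)\|_{L^r}.$$

Bounding the supremum over $b'$ by an $\ell^r$ norm, we obtain

$$\|\mathfrak m^\theta_{t,b}(\psi)\|_{L^r}\le C(r,\theta)\,[\psi]_r\qquad\text{if }r\theta>2.\tag{2.3}$$

**Definition 2.2.** A field is *tame* if, for every $r<\infty$ and $0<\theta\le\theta_0$, both $[\psi]_r$ and $\sup_{t,b}\|\mathfrak M^\theta_{t,b}(\psi)\|_{L^r}$ are bounded uniformly in $N$ and in the wave vectors and shifts on which $\psi$ depends.

Plane waves of bounded amplitude are tame. By (2.2), so are translates of $V^{(j)}(\eta_t)$ for $j\ge2$.

**Lemma 2.3.** *Products of tame fields are tame. The solutions of (F) and (B) with tame data $\zeta,\zeta'$ of the same phase are tame.*

*Proof.* The first statement follows from (2.3), Hölder's inequality and

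$$\mathfrak M^\theta(\psi\psi')\le\mathfrak m^{\theta/2}(\psi)\,\mathfrak M^{\theta/2}(\psi')+\mathfrak m^{\theta/2}(\psi')\,\mathfrak M^{\theta/2}(\psi).$$

For the second, note that Lemma 2.1 applies to both equations. Duhamel's formula with $\theta=0$ shows that $\psi$ is a field and that $\|\psi_t\|\lesssim N$. The law of $|\psi_t(x,i)|$ does not depend on $x$, so $[\psi]_2\lesssim1$.

Fix $\theta$ and $r>2/\theta$. The derivative $\mathbf D_h\psi$ solves the same equation, with source $\mathbf D_h\zeta-(\mathbf D_ha)\psi$. By (2.2),

$$|w_{b,\theta}(\mathbf D_ha_s)\psi_s|\lesssim|h|\,\mathfrak m^\theta_{s,b}(\psi).$$

Duhamel's formula, Lemma 2.1 and (2.3) then give

$$\|\mathfrak M^\theta_{t,b}(\psi)\|_{L^r}\le C(r,\theta)\big(1+[\psi]_r\big).\tag{2.4}$$

Since $w_{b,\theta}(b)=1$, we have $|\mathbf D\psi_t(b)|\le\mathfrak M^\theta_{t,b}(\psi)$. Thus (1.11) yields

$$[\psi]_r\le C(r,\epsilon)+\epsilon\,C(r,\theta)(1+[\psi]_r).$$

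For fixed $N$ the left hand side is finite. Choosing $\epsilon$ small bounds it uniformly, and (2.4) concludes the proof. ∎

### 2.2 The Stein kernel

The dynamics (2.1) contracts at rate $c_-$, and $\mathbb E\eta=0$. We can therefore define

$$\Theta_k(\eta)=\int_0^\infty\mathbb E[e_k\cdot\eta_t\mid\eta_0=\eta]\,dt,\qquad\tau_k=D\Theta_k,\qquad Y_k=\tau_k-\mathbb E\tau_k,\qquad Y_{k,l}=e_l\cdot Y_k.$$

For fixed $N$, the field $\tau_k$ is smooth and bounded, as are all its derivatives. It satisfies $D^*\tau_k=\eta_k$, and hence $\mathbb E[e_l\cdot\tau_k]=\mathbb E[\eta_k\eta_l]$. Consequently

$$\eta_k=\sum_l\delta_l\big(\mathbb E[\eta_k\eta_{-l}]+Y_{k,-l}\big).\tag{2.5}$$

For harmonic $V$ one has $Y=0$. In general, the entries of $Y$ are as small as the central limit theorem suggests.

**Proposition 2.4.** *Uniformly in the modes $k,l,l'$,*

$$\|Y_{k,l}\|_D+\|DY_{k,l}\|_D\lesssim N^{-1},\qquad\|D_{l'}Y_{k,l}\|_D\lesssim N^{-2}.\tag{2.6}$$

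*Moreover, uniformly in $k$, $n$, $y$, $i$ and the components,*

$$\operatorname{Var}\Big(\sum_xe^{\mathrm in\cdot x}\,a^{\alpha\alpha'}(x,i)\,Y_k^{\alpha''}(x+y,i)\Big)\lesssim1.\tag{2.7}$$

*Proof.* The derivative of $\eta_t$ with respect to $\eta_0$ is the propagator of (F). Taking adjoints gives $N\tau_k(\eta_0)=\mathbb E[\Psi_0\mid\eta_0]$, where $\Psi$ solves (B) with the tame source $Ne_k$.

Let $v_1,v_2$ be directions of the form $\mathsf P\zeta'$, with $\zeta'$ a tame function of $\eta_0$. We keep them frozen when differentiating. Denote by $\psi^1,\psi^2,\psi^{12}$ and $\Psi^1,\Psi^2,\Psi^{12}$ the corresponding derivatives of $\eta_t$ and $\Psi_t$. They solve the following equations.

* $\psi^j$ solves (F) with initial datum $v_j$ and no source.
* $\psi^{12}$ solves (F) with zero initial datum and source $-V'''[\psi^1,\psi^2]$.
* $\Psi^j$ solves (B) with source $-V'''[\psi^j,\Psi]$.
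* $\Psi^{12}$ solves (B) with source $-V''''[\psi^1,\psi^2,\Psi]-V'''[\psi^{12},\Psi]-V'''[\psi^1,\Psi^2]-V'''[\psi^2,\Psi^1]$.

By Lemma 2.3 all these fields are tame. Summing over bonds and using Jensen's inequality, we get

$$\|\tau_k\|+\|D_{v_1}\tau_k\|+\|D^2_{v_1,v_2}\tau_k\|\lesssim1.\tag{2.8}$$

Since $\tau_k$ is a gradient, $DY_{k,l}=D_l\tau_k$. Taking $v_1=Ne_l$ and $v_2=Ne_{l'}$ in (2.8) gives

$$\|DY_{k,l}\|\lesssim N^{-1},\qquad\|DD_{l'}Y_{k,l}\|\lesssim N^{-2}.$$

Summing the square of the second bound over $l'$ gives $\|D^2Y_{k,l}\|\lesssim N^{-1}$. The variable $Y_{k,l}$ is centred. So is $D_{l'}Y_{k,l}$, because $V$ is even and thus $\tau_k$ is an even function of $\eta$. Now (2.6) follows from (1.7).

The sum in (2.7) has the form $\zeta'\cdot Y_k$, where $\zeta'$ is a plane wave times a translated entry of $a$, and hence tame. Its gradient is the sum of two terms. The one in which $\zeta'$ is differentiated is bounded by $C|Y_k|$, since $V'''$ is bounded. The other equals $D_v\tau_k$ with $v=\mathsf P\zeta'$, by the symmetry of $D\tau_k$. We conclude by (1.7) and (2.8). ∎

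## 3 The crystal with conservative noise

We return to the dynamics (1.2). After describing its generator, we prove the two bounds of Theorem 1.2.

### 3.1 The operator $L$

Expand functions in Hermite polynomials of $p$, with coefficients in $L^2(\nu)$. The antisymmetric operator $A$ is the sum of

$$A_+=\sum_x(p_x-\partial_{p_x})\cdot\partial_x,\qquad A_-=-\sum_x\partial_x^*\cdot\partial_{p_x},\tag{3.1}$$

which respectively raise and lower the degree by one. In particular, for $F=F(\eta)$,

$$A_-(p_kF)=-\omega_k\delta_kF.\tag{3.2}$$

The operator $S$ is symmetric and preserves the degree. We use three properties, valid for both noises.

* (S1) $\langle F,-SF\rangle\gtrsim\sum_{\{x,y\}}\|F^{xy}-F\|^2$ for all $F$.
* (S2) $Sp_x=c\,(\Delta p)_x$ for a constant $c>0$.
* (S3) $\langle F,-SF\rangle\lesssim\|F\|^2$ if $F$ has degree at most three.

In case (b), (S1) is the Poincaré inequality on the sphere, because the exchange is the antipodal map. For (S3), note that $S_{xy}$ is bounded on polynomials of degree at most three, and annihilates the Hermite monomials involving neither $x$ nor $y$.

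Define $\|F\|_{\pm1}^2=\langle F,(\lambda-\gamma S)^{\pm1}F\rangle$. For a kernel $\Phi:\mathbb T^j\to L^2(\nu)$, define

$$|||\Phi|||^2=\sum_{n_1,\dots,n_j}\frac{\|\hat\Phi(n_1,\dots,n_j)\|^2}{\lambda+\omega_{n_1}^2+\dots+\omega_{n_j}^2}.$$

Let $\Phi^\Delta$ be $\Phi$ multiplied by the indicator that two of its arguments coincide, with $\Phi^\Delta=0$ for $j=1$. The next lemma is a version of the removal of the hard core in [LQSY].

**Lemma 3.1.** *Let $j\le3$, let $\mathfrak h_1,\dots,\mathfrak h_j$ be non-constant Hermite monomials on $\mathbb R^m$ of degree at most three, and set*

$$I(\Phi)=\sum_{x_1,\dots,x_j\text{ distinct}}\Phi(x_1,\dots,x_j)\prod_i\mathfrak h_i(p_{x_i}).$$

*Then*

$$\|I(\Phi)\|_{-1}\lesssim|||\Phi|||+|||\Phi^\Delta|||,\qquad|||\Phi^\Delta|||^2\lesssim\mathsf L\,\|\Phi^\Delta\|^2.$$

*Proof.* Given a test function $F$ and distinct points $x_i$, let $u(x_1,\dots,x_j)$ be the average over $p$ of $F\prod_i\mathfrak h_i(p_{x_i})$. Moving one point to an empty neighbouring site changes $u$ by the corresponding coefficient of $F^{xy}-F$. By Bessel's inequality and (S1), $\lambda\|u\|^2$ plus the sum of the squared increments along such moves is $O(\|F\|_1^2)$.

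Extend $u$ to $\mathbb T^j$ by copying its value at a nearest configuration of distinct points. In dimension two, configurations of distinct points at bounded distance are joined by a bounded number of such moves. Hence the extension satisfies $\lambda\|u\|^2+\|\nabla u\|^2\lesssim\|F\|_1^2$. Since $\langle I(\Phi),F\rangle=\langle\Phi-\Phi^\Delta,u\rangle$, the first bound follows by duality.

If a kernel is supported on $\{x_1=x_2\}$ and has restriction $\Phi'$ there, its Fourier transform is $N^{-1}\hat\Phi'(n_1+n_2,\dots)$. Summing over $n_1$ with $n_1+n_2$ fixed and using (1.6) gives the second bound. ∎

### 3.2 The variational principle and the upper bound

We need one half of the variational formula for the resolvent.

**Lemma 3.2.** *Let $g$ be real and smooth, and assume that $g$ and its derivatives grow at most polynomially. Then*

$$\frac{\langle J^i,g\rangle^2}{(\|g\|_1+\|Ag\|_{-1})^2}\le N^2\kappa_N(\lambda)\le\|J^i\|_{-1}^2.$$

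*Proof.* The dynamics preserves the level sets of $H$, which are compact. Smooth compactly supported functions are therefore invariant under the semigroup, and form a core. On this core,

$$\langle u,(\lambda-L)u\rangle=\|u\|_1^2,\qquad\langle(\lambda-L)u,g\rangle=\langle u,(\lambda-\gamma S)g+Ag\rangle.$$

Both identities extend to $u=(\lambda-L)^{-1}J^i$. The first gives $N^2\kappa_N(\lambda)=\langle u,J^i\rangle=\|u\|_1^2$, and hence the upper bound. The second gives $|\langle J^i,g\rangle|\le\|u\|_1(\|g\|_1+\|Ag\|_{-1})$. ∎

**Proposition 3.3.** *We have $\|J^i\|\lesssim N$ and $\kappa_N(\lambda)\lesssim\mathsf L$.*

*Proof.* Write $J^i=\sum_xp_x\cdot\mathcal J(x)$, with $\mathcal J(x)=-\frac12\big(V'(\eta_{x,i})+V'(\eta_{x-\mathsf e_i,i})\big)$. This field is odd in $\eta$, hence centred, and (1.7) gives $\|\hat{\mathcal J}(n)\|\lesssim1$ for all $n$. Thus $\|J^i\|\lesssim N$. By (S2) and (1.6), $\|J^i\|_{-1}^2\lesssim\sum_n(\lambda+\omega_n^2)^{-1}\lesssim N^2\mathsf L$. ∎

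### 3.3 Lower bound on the conductivity

The following proposition completes the proof of Theorem 1.2.

**Proposition 3.4.** *For $\lambda$ small and $N\ge1/\lambda$, we have $\kappa_N(\lambda)\gtrsim\log\mathsf L$.*

*Proof.* Set $\varepsilon=1/\mathsf L$ and

$$K_k=\frac{\mathbf 1\{\sqrt\lambda\le\omega_k\le\varepsilon\}}{\omega_k^2\log(1/\omega_k)},\qquad M=\sum_kK_k\asymp N^2\log\mathsf L.$$

Fix a direction $i$. For $k=(n,\alpha)$ let $B_k=-2\mathrm iK_k\tan(n_i/2)$, understood as zero when $K_k=0$. Then $B_{-k}=-B_k=\overline{B_k}$, and

$$\sum_k|B_k|^2\log(1/\omega_k)\lesssim M,\qquad\sum_k|B_k|\lesssim N^2\varepsilon.\tag{3.3}$$

We construct a real test function $g^i=g_0+g_1+g_2$ in three stages.

*The quadratic part.* Let

$$g_0=\sum_k\omega_k^{-1}B_k\,p_k\,\eta_{-k},\qquad X_{k,l}=B_kY_{-k,-l}.$$

Since $B$ is odd, $A_+g_0=0$. By (3.2) and (2.5),

$$A_-g_0=-\sum_kB_k\delta_k\eta_{-k}=-\sum_{k,l}\delta_k\delta_lX_{k,l}.\tag{3.4}$$

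The covariance in (2.5) drops out of (3.4). Indeed, $\mathbb E[\eta_{-k}\eta_l]$ vanishes unless $k$ and $l$ have the same wave vector, so the corresponding sum is $\sum_{k,l}B_k\mathbb E[\eta_{-k}\eta_{-l}]\delta_k\delta_l1$ over pairs with opposite wave vectors. It changes sign when $k$ and $l$ are exchanged.

By (S2) and (1.7), $\|g_0\|_1^2\lesssim\sum_k|B_k|^2\lesssim M$.

*The first corrector.* The function (3.4) does not depend on $p$, so the noise does not damp it, and we must cancel it. By (3.2), either $\delta_k$ or $\delta_l$ can be traded for a momentum, at the price of an inverse frequency. We give most of the weight to the higher frequency. Put

$$W'_{k,l}=-\frac{\omega_lX_{k,l}}{\omega_k^2+\omega_l^2},\qquad W''_{k,l}=-\frac{\omega_lX_{l,k}}{\omega_k^2+\omega_l^2},\qquad W=W'+W''.$$

Let $W_k(x)=\sum_lW_{k,l}f_l(x)$, and define $W_k'(x)$ and $W_k''(x)$ likewise. Set

$$G(x)=\sum_k\delta_kW_k(x),\qquad g_1=\sum_xp_x\cdot G(x).$$

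Since the $\delta_k$ commute, (3.2) gives $A_-g_1=\sum_{k,l}\delta_k\delta_lX_{k,l}=-A_-g_0$. By (1.8), (1.9), (2.6) and (1.6),

$$\|G\|_D^2\lesssim\|W\|_D^2+\|DW\|_D^2\lesssim\frac1{N^2}\sum_{k,l}\frac{|B_k|^2}{\omega_k^2+\omega_l^2}\lesssim M.\tag{3.5}$$

Writing $h_x=p_x\otimes p_x-\mathrm{Id}$ and $T(x)=\partial_xG(x)$, we have arrived at

$$A(g_0+g_1)=\sum_{z\ne x}(p_z\otimes p_x)\cdot\partial_zG(x)+\sum_xh_x\cdot T(x).\tag{3.6}$$

*The second corrector.* The last sum in (3.6) involves the kinetic energy, which the noise conserves. Estimating it directly would cost a factor $\mathsf L$. We therefore remove its longest waves. By (1.8),

$$T(x)=\sum_k\delta_k\big(s_k'(x)+s_k''(x)\big)+\rho(x),\tag{3.7}$$

where

$$s_k'(x)=\partial_xW_k'(x),\qquad s_k''(x)=\partial_xW_k''(x),\qquad\rho(x)=\sum_k\nabla^*(ae_k)(x)\otimes W_k(x).$$

By (1.10), $\hat s_k'(n)=N^{-1}\sum_{l+l'=n}\omega_{l'}D_{-l'}W'_{k,l}$. Hence (2.6) gives

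$$\|\hat s_k'(n)\|_D\lesssim N^{-3}|B_k|\sum_l\omega_l^{-1}\lesssim N^{-1}|B_k|.\tag{3.8}$$

Let $s_k$ be the Fourier projection of $s_k'$ onto $\{n:\omega_n\le\omega_k\}$, and define

$$\Gamma(x,y)=\sum_k\omega_k^{-1}s_k(x)\otimes f_k(y),\qquad g_2=\sum_{x\ne y}(h_x\otimes p_y)\cdot\Gamma(x,y).$$

By (1.6) and (3.8),

$$\|\Gamma\|_D^2\lesssim\sum_k|B_k|^2\lesssim M.\tag{3.9}$$

Together with (S3) and (3.5), this shows that $\|g^i\|_1^2\lesssim M$. The remaining estimate is contained in the next lemma, which we prove below.

**Lemma 3.5.** *We have $\|Ag^i\|_{-1}^2\lesssim M$.*

Granting the lemma, it remains to compute the overlap with the current. The average of $J^ip_k$ over $p$ is

$$-\tfrac12(1+e^{\mathrm in_i})\sum_xf_k(x)\cdot V'(\eta_{x,i}),$$

and $B_k$ was chosen so that $-\frac12(1+e^{\mathrm in_i})B_k=K_k(e^{\mathrm in_i}-1)$. Summing over the two directions, the overlaps of $J^i$ with the corresponding $g_0$ add up to

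$$\sum_kK_k\,\mathbb E[D_kU\,\eta_{-k}]=\sum_kK_k=M.$$

Moreover $\langle J^i,g_2\rangle=0$, because the degrees differ. By Proposition 3.3 and (3.5), $|\langle J^i,g_1\rangle|\lesssim N\sqrt M=o(M)$. Hence $\langle J^i,g^i\rangle\ge M/4$ for at least one $i$, and Lemma 3.2 gives $N^2\kappa_N(\lambda)\gtrsim M$. ∎

*Proof of Lemma 3.5.* Since $\sum_y\partial_y^*\cdot\Gamma(x,y)=\sum_k\delta_ks_k(x)$, equations (3.1) and (3.6) give

$$Ag^i=\sum_xh_x\cdot R(x)+\sum_{z\ne x}(p_z\otimes p_x)\cdot\partial_zG(x)+Q+A_+g_2.\tag{3.10}$$

Here

$$R(x)=T(x)-\sum_k\delta_ks_k(x)+\partial_x^*\cdot\Gamma(x,x),$$

and $Q$ arises when $A_-$ acts on the factor $h_x$ of $g_2$. It is a sum of boundedly many terms $I(\Phi)$ with $j=2$, where $\Phi(x,y)$ is an entry of $\partial_x^*\Gamma(x,y)$. We first study $T$, and then apply Lemma 3.1 to each term of (3.10).

*Step 1: the small parts of $T$.* We claim that $\rho=\rho_1+\nabla^*\rho_2$, where

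$$\Big\|\sum_k\delta_k\hat s_k''(n)\Big\|\lesssim\varepsilon,\qquad\|\hat\rho_1(n)\|\lesssim\varepsilon,\qquad\|\rho_2\|^2\lesssim M.\tag{3.11}$$

Argue as for (3.8), and then use (1.9) and Minkowski's inequality. This bounds the first quantity by a constant times

$$N^{-3}\sum_l|B_l|\Big(\sum_k\frac{\omega_l^2}{(\omega_k^2+\omega_l^2)^2}\Big)^{1/2}\lesssim N^{-2}\sum_l|B_l|\lesssim\varepsilon.$$

For $\rho$ we use the discrete Leibniz rule. With $b=(x,i')$, it gives

$$\rho_1(x)=\sum_{i'}\sum_k(ae_k)(b)\otimes\nabla_bW_k,\qquad\rho_2(b)=\sum_k(ae_k)(b)\otimes W_k(x+\mathsf e_{i'}).$$

The $e_k$ are orthonormal and $a$ is bounded, so $\|\rho_2\|^2\lesssim\|W\|^2\lesssim M$.

Next let $\mathsf M_k=\omega_k^2(\omega_k^2-\Delta)^{-1}$, which is convolution with a probability measure on $\mathbb T$. Since $\nabla W_k=\sum_l\omega_lW_{k,l}e_l$ and $Y_{-k}=\sum_lY_{-k,-l}e_l$,

$$\rho_1(x)=-\sum_{i'}\sum_kB_k\Big[(ae_k)(b)\otimes\big((1-\mathsf M_k)Y_{-k}\big)(b)+\big(a\,\mathsf M_kY_{-k}\big)(b)\otimes e_k(b)\Big].$$

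The entries of $e_k$ are plane waves of amplitude $O(N^{-1})$. By (2.7) and Minkowski's inequality, the standard deviation of $\hat\rho_1(n)$ is therefore $O(N^{-2}\sum_k|B_k|)=O(\varepsilon)$.

It remains to check that $\rho_1$ is centred. By translation invariance, $\mathbb E\rho_1(x)$ and $\mathbb E\rho_2(x,i')$ do not depend on $x$. So (3.7) gives $\mathbb E\rho_1=\mathbb ET$. Since $V$ is even, the reflection $(q_x,p_x)\mapsto(q_{-x},p_{-x})$ preserves the Gibbs measure. It reverses all modes, so it sends $g_1$ to $-g_1$. Hence $\mathbb ET(-x)=-\mathbb ET(x)$, and $\mathbb ET=0$. This proves (3.11).

*Step 2: restriction to a diagonal.* Suppose that a kernel $\Phi$ has Fourier support in $\{\omega_n\le\varepsilon\}$ with respect to its variable $x$. By (1.6) and Cauchy–Schwarz, $\sup_x|\Phi|^2\lesssim\varepsilon^2\sum_x|\Phi|^2$. Thus, for any other variable $z$,

$$\|\Phi\,\mathbf 1_{x=z}\|\lesssim\varepsilon\|\Phi\|.\tag{3.12}$$

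This applies to both variables of $\Gamma$ and of $D\Gamma$.

Let $\sigma(x)$ be an entry of $\partial_x^*\Gamma(x,x)$. By (1.10), $\hat\sigma(n)=N^{-1}D^*\nabla Z$, where $Z(x)$ is $e^{-\mathrm in\cdot x}$ times an entry of $\Gamma(x,x)$, placed in one component. So (1.9), (3.9) and (3.12) give

$$\|\hat\sigma(n)\|^2\lesssim\varepsilon^2N^{-2}M.\tag{3.13}$$

*Step 3: the term $R$.* By (3.7), $R$ is the sum of $\sum_k\delta_k(s_k'-s_k)$ and of the terms estimated in (3.11) and (3.13). Using (1.9) and (3.8) for the former, we find

$$|||R|||^2\lesssim\sum_k|B_k|^2\,\frac1{N^2}\sum_{n:\,\omega_n>\omega_k}\frac1{\omega_n^2}+\|\rho_2\|^2+\varepsilon^2\mathsf L\,(N^2+M)\lesssim M.$$

The sum over $n$ stops at $\omega_k$ rather than at $\sqrt\lambda$, so that (3.3) applies. This is the gain provided by $g_2$.

*Step 4: the off-diagonal part of (3.6).* Let $\Phi(z,x)=\partial_zG(x)$. By (1.10), its Fourier transform carries the factor $\omega_l$, where $l$ is dual to $z$. Hence $|||\Phi|||^2\le\|DG\|^2\lesssim M$.

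The diagonal of $\Phi$ is $T$. By (3.7), (3.8) and (3.11),

$$\|\hat T(n)\|^2\lesssim N^{-2}M+\omega_n^2\|\hat\rho_2(n)\|^2.$$

Since $\sum_{n,n'}(\lambda+\omega_n^2+\omega_{n'}^2)^{-1}\lesssim N^4$, we obtain

$$|||\Phi^\Delta|||^2=\frac1{N^2}\sum_{n,n'}\frac{\|\hat T(n+n')\|^2}{\lambda+\omega_n^2+\omega_{n'}^2}\lesssim M+\|\rho_2\|^2\lesssim M.$$

*Step 5: the term $Q$.* Let $\Phi(x,y)=\partial_x^*\Gamma(x,y)$, and let $\Gamma_k=\omega_k^{-1}s_k$. This function of $x$ contains only frequencies at most $\omega_k$. Arguing as for (3.13),

$$\|\hat\Phi(n,k)\|\lesssim N^{-1}(\omega_n+\omega_k)\|\Gamma_k\|_D.$$

Hence $|||\Phi|||^2\lesssim\|\Gamma\|_D^2\lesssim M$. By (3.13), $\mathsf L\|\Phi^\Delta\|^2\lesssim\varepsilon^2\mathsf LM\le M$.

*Step 6: the term $A_+g_2$.* Let $\Phi(x,y,z)=\partial_z\Gamma(x,y)$, so that

$$\hat\Phi(n,k,l)=\omega_lD_{-l}\hat\Gamma(n,k),$$

which vanishes unless $\omega_n\le\omega_k\le\varepsilon$. According to whether $z\notin\{x,y\}$, $z=x$ or $z=y$, the function $A_+g_2$ splits into terms of the form $I(\Phi)$, $I(\Phi_1)$ and $I(\Phi_2)$, where

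$$\Phi_1(x,y)=\Phi(x,y,x),\qquad\Phi_2(x,y)=\Phi(x,y,y).$$

By (3.12), the diagonal parts of all three kernels have squared norm $O(\varepsilon^2M)$, so they contribute $O(\varepsilon^2\mathsf LM)$. Also $|||\Phi|||^2\le\|D\Gamma\|^2\lesssim M$.

For $\Phi_1$ we have

$$\hat\Phi_1(n',k)=N^{-1}\sum_n\omega_{n'-n}D_{n-n'}\hat\Gamma(n,k),\qquad\omega_{n'-n}\le\omega_{n'}+\omega_k.$$

The factor $\omega_{n'}+\omega_k$ is absorbed by the denominator in $|||\cdot|||$. The sum has $O(N^2\varepsilon^2)$ terms, so Cauchy–Schwarz gives $|||\Phi_1|||^2\lesssim\varepsilon^2\|D\Gamma\|^2$.

For $\Phi_2$ we have

$$\hat\Phi_2(n,n')=N^{-1}\sum_k\omega_{n'-k}D_{k-n'}\hat\Gamma(n,k),\qquad\omega_{n'-k}\le\omega_{n'}+\omega_k.$$

The part with $\omega_{n'}$ is treated as for $\Phi_1$. For the part with $\omega_k$, we apply Minkowski's inequality to the sum over $n'$, and then use (3.8) and (3.3). Its contribution to $|||\Phi_2|||^2$ is at most

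$$\sum_n\frac1{\lambda+\omega_n^2}\Big(\frac1N\sum_k\omega_k\|D\hat\Gamma(n,k)\|\Big)^2\lesssim N^2\mathsf L\Big(\frac1{N^2}\sum_k|B_k|\Big)^2\lesssim N^2\varepsilon^2\mathsf L\lesssim M.$$

By Lemma 3.1, every term of (3.10) thus has squared $\|\cdot\|_{-1}$ norm $O(M)$, which proves the lemma. ∎

## References

[BBO1] G. Basile, C. Bernardin, S. Olla. Momentum conserving model with anomalous thermal conductivity in low dimensional systems. *Phys. Rev. Lett.* 96 (2006).

[BBO2] G. Basile, C. Bernardin, S. Olla. Thermal conductivity for a momentum conservative model. *Comm. Math. Phys.* 287 (2009).

[BE] D. Bakry, M. Émery. Diffusions hypercontractives. *Séminaire de Probabilités XIX* (1985).

[BG] C. Bernardin, P. Gonçalves. Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions. *Comm. Math. Phys.* 325 (2014).

[BLR] F. Bonetto, J. L. Lebowitz, L. Rey-Bellet. Fourier's law: a challenge to theorists. In *Mathematical Physics 2000*.

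[CES] G. Cannizzaro, D. Erhard, P. Schönbauer. 2D anisotropic KPZ at stationarity: scaling, tightness and nontriviality. *Ann. Probab.* 49 (2021).

[CK] G. Cannizzaro, J. Kiedrowski. Stationary stochastic Navier–Stokes on the plane at and above criticality. arXiv preprint (2021).

[CMT] G. Cannizzaro, Q. Moulard, F. Toninelli. Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.

[D] B. Doyon. Diffusion and superdiffusion from hydrodynamic projections. arXiv:1912.01551.

[DMS] J. Dolbeault, C. Mouhot, C. Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. *Trans. Amer. Math. Soc.* 367 (2015).

[G] L. Gross. Logarithmic Sobolev inequalities. *Amer. J. Math.* 97 (1975).

[HS] B. Helffer, J. Sjöstrand. On the correlation for Kac-like models in the convex case. *J. Stat. Phys.* 74 (1994).

[LL] A. Lippi, R. Livi. Heat conduction in two-dimensional nonlinear lattices. *J. Stat. Phys.* 100 (2000).

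[LLP1] S. Lepri, R. Livi, A. Politi. Thermal conduction in classical low-dimensional lattices. *Phys. Rep.* 377 (2003).

[LLP2] S. Lepri, R. Livi, A. Politi. Anomalous transport in the Fermi–Pasta–Ulam–Tsingou model: a review and open problems. arXiv:2602.15512.

[LQSY] C. Landim, J. Quastel, M. Salmhofer, H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. *Comm. Math. Phys.* 244 (2004).

[LRY] C. Landim, J. A. Ramírez, H.-T. Yau. Superdiffusivity of two dimensional lattice gas models. *J. Stat. Phys.* 119 (2005).

[M] Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.

[MO] D. Marahrens, F. Otto. Annealed estimates on the Green function. *Probab. Theory Related Fields* 163 (2015).

[NS] A. Naddaf, T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* 183 (1997).

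[P] T. Prosen. Lower bounds on high-temperature diffusion constants from quadratically extensive almost conserved operators. arXiv:1310.8629.

[St] E. M. Stein. Note on singular integrals. *Proc. Amer. Math. Soc.* 8 (1957).

[TV] B. Tóth, B. Valkó. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. *J. Stat. Phys.* 147 (2012).

[WHL] L. Wang, B. Hu, B. Li. Logarithmic divergent thermal conductivity in two-dimensional nonlinear lattices. *Phys. Rev. E* 86 (2012).
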